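# Exponential growth of the vorticity gradient for open sets of 2D Euler flows, and on closed surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the unforced incompressible Euler equation on a compact surface of genus one with boundary, for example a flat torus with a fixed obstacle of any size and shape. Suppose that the vorticity is nonnegative and nonzero and that the mean flow is fast. We prove that every nonseparating material loop is then stretched exponentially for all time. This gives an open set of smooth data whose vorticity gradient grows exponentially, even in $L^1$. It also gives real-analytic data with exponential gradient growth on closed hyperbolic surfaces of every genus $g\ge2$, and vortex patches whose perimeter grows exponentially. The proof adapts the forcing principle of Alves and Pirnapasov to non-periodic trajectories.

## 1. Introduction

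On a compact oriented Riemannian surface $M$, the Euler equation is

$$\partial_tu+\nabla_uu=-\nabla P,\qquad \operatorname{div}u=0,\qquad u\text{ tangent to }\partial M. \tag{1}$$

Smooth data give unique global smooth solutions [Ta]. The vorticity $\omega=\operatorname{curl}u$ is transported by the flow $\Phi_t$ of $u$. A classical problem, going back to Yudovich (see [Yu2, DE]), asks how fast and how commonly $\nabla\omega$ grows.

### 1.1. Previous results

Kiselev and Šverák [KS] constructed a solution in the disc with double exponential growth of $\|\nabla\omega\|_{L^\infty}$. See [Xu] for symmetric domains and [CFQ] for the hemisphere. These constructions use an exact symmetry, and the growth takes place at the boundary. To my knowledge, the following three questions have remained open.

**A. Is there an open set of smooth data with exponential growth?** Kiselev and Šverák suggested that exponential and double exponential growth "should be fairly common in domains with boundary" [KS, §5]. The best known rate for an open set is due to Jeong, Yao and Zhou [JYZ]. On the flat torus they obtain
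$$\limsup_{t\to\infty}\frac{\|\nabla\omega(t)\|_{L^\infty}}{t\log t}=\infty .$$
Alazard and Said [AS] proved unbounded growth, without a rate, for a residual set of data.

**B. Can the vorticity gradient of a smooth solution on a closed surface grow exponentially?** The best known rates are the superlinear ones of Denisov [De] and [JYZ]. On the torus, Zlatoš [Zl] obtained exponential growth of $\nabla\omega$ for vorticity of class $C^{1,\alpha}$, and of $\nabla^2\omega$ for smooth vorticity. In the plane, Chen and Zhang [CZ] recently obtained rates $\exp(o(t))$ with finite energy, and double exponential growth with infinite energy and unbounded velocity.

**C. Can $\|\nabla\omega\|_{L^1}$, or the perimeter of a vortex patch, grow exponentially?** The best perimeter bound I know is linear, due to Drivas, Elgindi and Jeong [DEJ]. Boyland [Bo] proved exponential growth of $\|\nabla\omega\|_{L^1}$ for fluids driven by externally moved stirring rods.

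We answer all three questions affirmatively.

### 1.2. Results

From now on, $M$ is a compact connected oriented smooth Riemannian surface **of genus one**, with $q\ge1$ boundary circles $\partial_1,\dots,\partial_q$. The metric is arbitrary. The basic example is the flat torus with finitely many smooth discs removed. It describes doubly periodic planar flow past fixed obstacles, with periodic pressure.

We write $\omega^\pm=\max(\pm\omega,0)$. Length means one-dimensional Hausdorff measure.

**Theorem 1.** *For all $a,B>0$ there are $\varepsilon,\lambda,U_0>0$, depending only on $M,a,B$, with the following property. Let $u$ be a smooth solution of (1) whose initial data satisfy*

$$\|\omega_0\|_{L^\infty}+\sum_j\Big|\oint_{\partial_j}u_0\Big|<B,\qquad \int_M\omega_0^+>a,\qquad\int_M\omega_0^-<\varepsilon,\qquad U:=\|u_0\|_{L^2}>U_0. \tag{2}$$

*(i) For every smooth nonseparating simple closed curve $\gamma$ in the interior of $M$, there is $c_\gamma>0$, depending only on $M$ and $\gamma$, such that*
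$$\operatorname{length}\Phi_t(\gamma)\ge c_\gamma\, e^{\lambda\sqrt U\,t}\qquad\text{for all }t\ge1 .$$

*(ii) There is a set $\mathcal G\subset C^\infty(M)$, depending only on $M$, which is $C^0$-open and $C^\infty$-dense, such that if $\omega_0\in\mathcal G$ then, for some $c>0$,*
$$\|\nabla\omega(t)\|_{L^1}\ge c\,e^{\lambda\sqrt U\,t}\qquad\text{for all }t\ge1 .$$

Call a nonzero vector field a *stream* if it is divergence-free, curl-free, tangent to $\partial M$, and has zero circulation around each $\partial_j$. Streams always exist (§2). Let $w$ be any smooth initial datum with nonnegative, nonzero vorticity, and let $h$ be a stream. Then $w+Ah$ satisfies (2), with suitable $a$ and $B$, for all large $A$.

So (2) defines a nonempty $C^1$-open set of smooth velocities. On an open dense subset of it, every norm $\|\nabla\omega\|_{L^p}$, $1\le p\le\infty$, grows at least exponentially. No symmetry is assumed, and the data need not be close to any particular solution.

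Let $J$ denote rotation by $\pi/2$.

**Theorem 2.** *Let $\Sigma$ be a closed oriented Riemannian surface with an isometric reflection whose fixed set cuts $\Sigma$ into two copies of a genus one surface $M$. Let $\omega_0\in C^\infty(\Sigma)$ be odd under the reflection, with $\omega_0|_M\ge0$ and $\omega_0|_M\in\mathcal G$. Every stream $h$ on $M$ extends to a harmonic field on $\Sigma$. There are $c,\lambda>0$ such that, for all large $A$, the smooth solution on $\Sigma$ with $u_0=J\nabla\Delta^{-1}\omega_0+Ah$ satisfies*
$$\|\nabla\omega(t)\|_{L^1(\Sigma)}\ge c\,e^{\lambda\sqrt A\,t}\qquad\text{for all }t\ge1 .$$
*Moreover, for every $g\ge2$ there is a closed hyperbolic surface of genus $g$ with real-analytic initial data for which $\|\nabla\omega(t)\|_{L^1}$ grows at least exponentially.*

**Theorem 3.** *Theorem 1(i) also holds for Yudovich solutions. In particular, let $E$ be a smooth annulus in the interior of $M$ with nonseparating core. If $\omega_0=\mathbf 1_E$ and (2) holds, then the boundary of the patch $\Phi_t(E)$ has length at least $c\,e^{\lambda\sqrt U t}$ for all $t\geq 1$, with $c>0$.*

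The topology of the surface is essential to the proof. We claim nothing for bounded planar domains, the sphere, or the flat torus without obstacles.

### 1.3. Method and credit

Alves and Pirnapasov [AP] show that a finite set of orbits of a Reeb flow can force exponential stretching, whatever the flow does elsewhere. Homotopy information in the complement of these orbits forces exponentially many trajectories from a given curve to each member of a family of parallel test curves. Integrating over the family gives exponential growth of length.

We follow this scheme. It suits the Euler equation because it needs no control of $\nabla u$. Our forcing orbits are an obstacle and one fluid particle. There are three steps.

1. Vorticity of one sign makes the direction of the mean flow rotate monotonically forever (§2).
2. A trajectory with a net count of $Q$ left turns forces about $2^{Q/3}$ intersections with each test curve (§3). This elementary inequality replaces the contact homology of [AP], and needs no periodicity.
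3. The rotating mean flow makes some particle achieve $Q\gtrsim\sqrt U\,t$ (§4).

That the harmonic part of an Euler flow can evolve on surfaces with genus is known [DE, Y+]. Step 2 combines counting quasimorphisms in the style of Brooks [Br] with the logarithmic surgery bound of Lickorish and Hempel [He]. It is inspired by work on point-pushing maps [Kr, KLS]. Averaging quasimorphisms over trajectories goes back to [GG, Po], and was related to entropy in [BM]. The passage from material curves to generic vorticities follows [Bo].

## 2. The mean flow rotates

We use only the following standard properties of solutions.

* **(E1)** The velocity is continuous and generates an isotopy $\Phi_t$ of area-preserving homeomorphisms of $M$, with $\omega(t)\circ\Phi_t=\omega_0$.
* **(E2)** The norm $\|u\|_{L^2}$ and the circulations $\oint_{\partial_j}u$ are conserved.
* **(E3)** For every smooth divergence-free field $h$ tangent to $\partial M$,
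$$\frac d{dt}\int_M\langle u,h\rangle=-\int_M\omega\,\langle Ju,h\rangle .$$

Property (E3) follows from $\nabla_uu=\omega Ju+\nabla|u|^2/2$. All three properties also hold for Yudovich solutions, that is, solutions with bounded vorticity [Yu1]. As usual, these are obtained as uniform limits, on bounded time intervals, of uniformly log-Lipschitz smooth solutions.

Let $\mathcal H$ be the space of divergence-free, curl-free fields tangent to $\partial M$. By Hodge theory, $h\mapsto[h^\flat]$ is an isomorphism $\mathcal H\to H^1(M;\mathbb R)$, where $h^\flat=\langle h,\cdot\rangle$. Let $\mathcal H_0\subset\mathcal H$ be the subspace with zero boundary circulations. Its nonzero elements are the streams. Since $M$ has genus one, $\dim\mathcal H_0=2$.

**Lemma 4.** *There is an $L^2$-orthonormal basis $h_1,h_2$ of $\mathcal H_0$ such that $\rho:=\langle h_1,Jh_2\rangle$ is positive in the interior of $M$.*

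*Proof.* Let $h$ be a stream. The form $h^\flat+i(Jh)^\flat$ is holomorphic, and it is real along $\partial M$. By Schwarz reflection it extends to the double of the Riemann surface $M$. The double has Euler characteristic $-2q$, so the extension has exactly $2q$ zeros, counted with multiplicity.

On each $\partial_j$, the tangential component of $h$ has mean zero, so $h$ vanishes at least twice there. This accounts for all the zeros. Thus no stream vanishes in the interior.

Any basis of $\mathcal H_0$ is therefore pointwise independent in the interior, so $\rho$ has a strict constant sign there. Replace $h_2$ by $-h_2$ if necessary. ∎

Write
$$u=m_1(t)h_1+m_2(t)h_2+v(t),\qquad v(t)\perp\mathcal H_0,$$
and put $m=m_1+im_2\in\mathbb C=\mathbb R^2$.

**Lemma 5.** *Given $a,B>0$, there are $\varepsilon,\kappa>0$, $K\ge2$ and $U_0\ge1$ such that (2) implies the following for all $t\geq0$, with $m=|m|e^{i\theta}$:*

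$$\|v\|_{L^\infty}\le K,\qquad U/2\le|m|\le U,\qquad\kappa\le\dot\theta\le K. \tag{3}$$

*Proof.* By (E1) and (E2), all quantities in (2) are conserved. Below, $C$ depends only on $M$.

Solve $\Delta\psi=\omega$ with $\psi|_{\partial M}=0$. Then $\|\nabla\psi\|_{L^\infty}\le CB$. The field $J\nabla\psi$ is orthogonal to $\mathcal H$, and $u-J\nabla\psi\in\mathcal H$. Hence $v-J\nabla\psi$ lies in the orthogonal complement of $\mathcal H_0$ in $\mathcal H$. An element of this finite-dimensional space is determined by its boundary circulations, and here these are bounded by $CB$. So $\|v\|_{L^\infty}\le CB$.

Since $U^2=|m|^2+\|v\|_{L^2}^2$, we get $U/2\le|m|\le U$ when $U_0$ is large.

Applying (E3) to $h_1$ and $h_2$ gives
$$|\dot m-i\Omega m|\le CB^2,\qquad\text{where }\ \Omega(t)=\int_M\rho\,\omega(t).$$
By Lemma 4 we can choose $\rho_1>0$ with $B\cdot\operatorname{area}\{\rho<\rho_1\}\le a/2$. Set $\varepsilon=a\rho_1/(4\|\rho\|_{L^\infty})$ and $\kappa=a\rho_1/8$. Then
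$$B\|\rho\|_{L^1}\ \ge\ \Omega\ \ge\ \rho_1\int_{\{\rho\ge\rho_1\}}\omega^+-\varepsilon\|\rho\|_{L^\infty}\ \ge\ 2\kappa .$$
Finally, $|\dot\theta-\Omega|\le 2CB^2/U\le\kappa$ when $U_0$ is large. ∎

### Coordinates

Consider the $\mathbb R^2$-valued form $\eta=\big((Jh_2)^\flat,-(Jh_1)^\flat\big)$. It is closed, it vanishes on vectors tangent to $\partial M$, and

$$\eta(u)=\rho\,m+\eta(v). \tag{4}$$

Cap each boundary circle with a disc, obtaining a smooth torus $T\supset M$. The periods of $\eta$ define a homomorphism $H_1(T;\mathbb Z)\to\mathbb R^2$.

This homomorphism is an isomorphism onto a lattice $\Lambda=\mathbb Ze_1+\mathbb Ze_2$. Otherwise $(Jh)^\flat=d\varphi$ for some stream $h$, with $\varphi$ constant on each $\partial_j$. Stokes' theorem would then give
$$\int_M|h|^2=\int_Mh^\flat\wedge d\varphi=-\sum_j\varphi|_{\partial_j}\oint_{\partial_j}h^\flat=0,$$
which is impossible.

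Identify $T$ with $\mathbb R^2/\Lambda$ by a diffeomorphism that induces the period isomorphism. After an isotopy, we may assume that the centre $p$ of one cap is $0$, and that all caps lie in a small disc about $p$. In particular, the interior of $M$ contains the two families of *test curves*

$$\beta^1_s=se_2+\mathbb Re_1,\qquad\beta^2_s=se_1+\mathbb Re_2\pmod\Lambda,\qquad s\in[\tfrac13,\tfrac23]. \tag{5}$$

Let $dz$ be the standard $\mathbb R^2$-valued form on $T$. On $M$, the form $\eta-dz$ has zero periods, so it is the differential of a bounded function.

Let $x(t)$ be any particle trajectory, and let $z(t)$ be a lift of it to $\mathbb R^2$. By (3) and (4),

$$\Big|z(t)-z(t_0)-\int_{t_0}^t\rho(x(t'))\,m(t')\,dt'\Big|\le R\qquad\text{for }0\le t-t_0\le1 . \tag{6}$$

The constant $R$ depends only on $M,a,B$, and not on $U$.

## 3. A forcing inequality

This section is purely topological. Here a *curve* is a nonseparating Jordan curve in $T$. A curve is *straight* if it is the image of a line in $\mathbb R^2$.

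We use two classical facts of surface topology [Ep, Mo]. Every curve is ambient isotopic in $T$ to a straight one. Every finite graph embedded in $T$ can be made polygonal by a homeomorphism of $T$.

### 3.1. Counting left turns

Let $S=T\setminus\{p\}$. Let $\widetilde S$ be its universal cover, with covering map $\pi:\widetilde S\to\mathbb R^2\setminus\Lambda$. Tile $\mathbb R^2$ by the lattice translates of the closed parallelogram spanned by $e_1,e_2$, and let $d$ be its diameter. With their corners removed, these parallelograms lift to *tiles* of $\widetilde S$.

The dual graph $\mathcal T$ of this tiling is the Cayley tree of the free group $\pi_1(S)$. We identify its vertices with the tiles. It has two standard properties.

* A path in $\widetilde S$ from one tile to another meets, in order, the sides corresponding to the edges of the geodesic in $\mathcal T$ between these tiles.
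* Every nontrivial deck transformation has an axis in $\mathcal T$. This axis lies in every nonempty subtree invariant under the transformation.

For a tile $\xi$, let $c(\xi)\in\mathbb R^2$ be the centre of the parallelogram $\pi(\xi)$. For each $\tilde x\in\widetilde S$, choose a tile $[\tilde x]$ containing it.

Write $X\times Y=X_1Y_2-X_2Y_1$. Call a triple $(Z_1,Z_2,Z_3)$ of points in $\mathbb R^2$ *$r$-positive* if
$$(Z_2'-Z_1')\times(Z_3'-Z_2')>0\qquad\text{whenever }|Z_i'-Z_i|\le r\text{ for }i=1,2,3 .$$
Put $X=Z_2-Z_1$ and $Y=Z_3-Z_2$. Expanding the product shows that a sufficient condition is

$$X\times Y>2r(|X|+|Y|)+4r^2. \tag{7}$$

Fix $r\ge d$. A *left turn* is an oriented geodesic segment of $\mathcal T$ containing three vertices whose centres, taken in order, form an $r$-positive triple. Let $N(\xi,\xi')$ be the largest number of pairwise edge-disjoint left turns in the oriented geodesic from $\xi$ to $\xi'$. Define
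$$Q(\xi,\xi')=N(\xi,\xi')-N(\xi',\xi).$$
Clearly $Q$ is antisymmetric, and $|Q(\xi,\xi')|\le\operatorname{dist}_{\mathcal T}(\xi,\xi')$.

Call a subtree *flat* if the centres of its vertices lie within distance $d$ of one line. No three such centres are $r$-positive, since they can be moved onto that line. Hence $Q(\xi,\xi')=0$ whenever $\xi$ and $\xi'$ lie in a common flat subtree.

**Lemma 6.** *For all vertices $\xi,\xi',\xi''$,*
$$|Q(\xi,\xi'')-Q(\xi,\xi')-Q(\xi',\xi'')|\le3 .$$

*Proof.* Suppose first that $\xi'$ lies on the geodesic from $\xi$ to $\xi''$. In an edge-disjoint family of subsegments, at most one has $\xi'$ in its interior. So
$$N(\xi,\xi'')-N(\xi,\xi')-N(\xi',\xi'')\in\{0,1\}.$$
The same holds for the reverse orientation. The error for $Q$ is therefore at most $1$ in this case.

In general, split each of the three geodesics at the median of $\xi,\xi',\xi''$, and use antisymmetry. ∎

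### 3.2. Curves determine flat subtrees

For a curve $\alpha\subset S$, a *region of $\alpha$* is a component of the preimage of $S\setminus\alpha$ in $\widetilde S$.

**Lemma 7.** *For each curve $\alpha\subset S$ there is a constant $C_\alpha$ with the following property. Each region $W$ of $\alpha$ has an associated nonempty flat subtree $\mathcal T(W)$, invariant under the stabilizer of $W$ in the deck group, such that*
$$\operatorname{dist}_{\mathcal T}([\tilde x],\mathcal T(W))\le C_\alpha\qquad\text{for all }\tilde x\in W\text{ lying over }M .$$
*If $\alpha$ is straight, then $[\tilde x]\in\mathcal T(W)$ for all $\tilde x\in W$.*

*Proof.* Suppose first that $\alpha$ is straight. Let $\mathcal T(W)$ consist of the tiles meeting $W$. These form a subtree because $W$ is path connected, and this subtree is invariant under the stabilizer of $W$.

The set $\pi(W)$ lies between two consecutive lines covering $\alpha$. These lines are at most $d$ apart, since one of $e_1,e_2$ is transverse to them. So the centres of the tiles of $\mathcal T(W)$ lie within distance $d$ of the middle line.

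For general $\alpha$, take an isotopy $\chi_s$ of $T$ with $\chi_0=\mathrm{id}$ and $\chi_1(\alpha)$ straight. Replacing $\chi_s$ by $\chi_s-\chi_s(p)$, we may assume that it fixes $p$. Its lift $\tilde\chi_s$ to $\widetilde S$, starting at the identity, commutes with the deck group. So $\tilde\chi_1(W)$ is a region of a straight curve and has the same stabilizer as $W$. Set $\mathcal T(W)=\mathcal T(\tilde\chi_1(W))$.

Choose a compact set $F\subset\widetilde S$ projecting onto $M$. The compact set $\bigcup_{s\in[0,1]}\tilde\chi_s(F)$ meets finitely many tiles. By equivariance, the distance from $[\tilde x]$ to $[\tilde\chi_1(\tilde x)]$ is bounded uniformly over all $\tilde x$ lying over $M$. This gives $C_\alpha$. ∎

### 3.3. Surgery

Call two curves *adjacent* if they are disjoint, or if they meet in a single point at which they cross.

**Lemma 8.** *Let $\alpha,\beta$ be curves avoiding two points $p,x'$, with $1\le n=\#(\alpha\cap\beta)<\infty$. Then there are curves $\alpha=\alpha_0,\alpha_1,\dots,\alpha_k=\beta$, all avoiding $p$ and $x'$, such that consecutive curves are adjacent and $k\le\log_2n+4$.*

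*Proof.* The union $\alpha\cup\beta$ is a finite graph, so we may assume that it is polygonal. Let $\alpha_1$ be a nearby parallel copy of $\alpha$. It meets $\beta$ in at most $2n$ points, all of them crossings. Every new curve below can be perturbed to avoid $p$ and $x'$.

Suppose that $\alpha_i$ meets $\beta$ in $n'$ points, all of them crossings. If $n'\le1$, finish with $\alpha_{i+1}=\beta$. Otherwise cut $T$ along $\alpha_i$. This gives an annulus, in which $\beta$ becomes $n'$ disjoint arcs.

*Case 1: no arc joins the two boundary circles.* Then each arc cuts off a disc, and some core circle of the annulus misses all the arcs. Take this circle as $\alpha_{i+1}$, and finish with $\alpha_{i+2}=\beta$.

*Case 2: some arc $\beta'$ joins the two boundary circles.* Since $n'\ge2$, its endpoints are distinct points of $\alpha_i$. One of the two subarcs of $\alpha_i$ between them, say $\alpha'$, has at most $(n'-2)/2$ crossings with $\beta$ in its interior. Let $\alpha_{i+1}$ be a nearby parallel copy of the simple closed curve $\alpha'\cup\beta'$.

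The two ends of $\beta'$ lie on opposite sides of $\alpha_i$. Hence $\alpha_{i+1}$ crosses $\alpha_i$ exactly once, and so it is nonseparating. It crosses $\beta$ once near each interior crossing of $\alpha'$, and once more near one endpoint of $\alpha'$. It therefore has at most $n'/2$ crossings with $\beta$.

Case 2 occurs at most $\log_2(2n)$ times. Thus $k\le1+\log_2(2n)+2$. ∎

### 3.4. The inequality

**Proposition 9.** *Let $(\Phi_t)$ be an isotopy of homeomorphisms of $T$ fixing $p$, with $\Phi_0=\mathrm{id}$. Let $\widetilde\Phi_t$ be its lift to $\widetilde S$ starting at the identity. Let $\gamma,\beta\subset S$ be curves, with $\beta$ straight. Fix $t$ and a point $x\in M\setminus\gamma$ with $\Phi_t(x)\notin\beta$. If $n=\#(\Phi_t(\gamma)\cap\beta)\ge1$, then for every lift $\tilde x$ of $x$,*
$$Q\big([\tilde x],[\widetilde\Phi_t(\tilde x)]\big)\le3\log_2n+C_\gamma+15 .$$

*Proof.* We may assume that $n<\infty$. Put $x'=\Phi_t(x)$ and $\tilde x'=\widetilde\Phi_t(\tilde x)$. Take the curves $\Phi_t(\gamma)=\alpha_0,\dots,\alpha_k=\beta$ given by Lemma 8.

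Let $W_i$ be the region of $\alpha_i$ containing $\tilde x'$, and let $H_i$ be its stabilizer. Identify the deck group with $\pi_1(S,x')$ by means of $\tilde x'$. Then $H_i$ is the image of $\pi_1(S\setminus\alpha_i,x')$.

We claim that $H_{i-1}\cap H_i\ne\{1\}$. It suffices to find a loop at $x'$ that misses both $\alpha_{i-1}$ and $\alpha_i$ and is noncontractible in $S$.

* If the two curves are disjoint, they cut $T$ into two annuli. Take a core loop through $x'$ that avoids $p$.
* If they cross once, their complement in $T$ is an open disc containing $x'$ and $p$. Take a loop in this disc going once around $p$. It represents a commutator of free generators, so it is nontrivial.

Let $W$ be the region of $\gamma$ containing $\tilde x$. Then $W_0=\widetilde\Phi_t(W)$. Since $\widetilde\Phi_t$ commutes with the deck group, the stabilizer of $W$ is also $H_0$. Put
$$\mathcal T_0=\mathcal T(W),\qquad\mathcal T_i=\mathcal T(W_i)\quad(1\le i\le k).$$
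Each $\mathcal T_i$ is flat and $H_i$-invariant. Both $\mathcal T_{i-1}$ and $\mathcal T_i$ contain the axis of any nontrivial element of $H_{i-1}\cap H_i$. So for $1\le i\le k$ we can choose a vertex $\xi_i\in\mathcal T_{i-1}\cap\mathcal T_i$.

By Lemma 7, there is $\xi_0\in\mathcal T_0$ within distance $C_\gamma$ of $[\tilde x]$, and the vertex $\xi_{k+1}:=[\tilde x']$ lies in $\mathcal T_k$. For $0\le i\le k$, both $\xi_i$ and $\xi_{i+1}$ lie in $\mathcal T_i$, so $Q(\xi_i,\xi_{i+1})=0$. Applying Lemma 6 $k+1$ times gives
$$Q([\tilde x],[\tilde x'])\le C_\gamma+3(k+1)\le C_\gamma+3\log_2n+15. \qquad∎$$

## 4. Particles keep turning left

Let $u$ satisfy (2), with the constants of Lemma 5. For $x\in M$, let $x(t)=\Phi_t(x)$. Let $\tilde x(t)$ be a lift of this path to $\widetilde S$, and put $z(t)=\pi(\tilde x(t))$. Define $Q$ using $r=R+d$, with $R$ as in (6).

**Proposition 10.** *There is $L=L(M,a,B)$ such that, after increasing $U_0$, the following holds. For each $t\ge1$ there is a set of points $x\in M$ of positive area for which*
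$$Q([\tilde x(0)],[\tilde x(t)])\ge\frac{\sqrt U\,t}{48L}.$$

*Proof.* Put $\tau=\pi/(2K)\le1$. A *window* is a time interval $I=[t_0,t_*]$ of length at most $\tau$. On a window, define
$$y(t)=z(t_0)+\int_{t_0}^t\rho(x(t'))\,m(t')\,dt' .$$
By (6), $|y-z|\le R$ on $I$.

Since $\rho\ge0$, we have $\dot y=|\dot y|e^{i\theta}$. By (3), $\theta$ is increasing, and it increases by at most $\pi/2$ on $I$. Therefore

$$\dot y(t)\times\dot y(t')\ge0\quad\text{and}\quad\langle\dot y(t),\dot y(t')\rangle\ge0\qquad\text{for }t\le t'\text{ in }I. \tag{8}$$

**Step 1: the geodesic in the tree follows $y$.** Let $\xi_0,\dots,\xi_n$ be the geodesic from $[\tilde x(t_0)]$ to $[\tilde x(t_*)]$. For $1\le j\le n$, let $t_j$ be the first time in $I$ at which $\tilde x(t)$ meets the common side of $\xi_{j-1}$ and $\xi_j$. Put $t_{n+1}=t_*$.

Then $t_0\le t_1\le\dots\le t_{n+1}$, and both $\tilde x(t_j)$ and $\tilde x(t_{j+1})$ lie in $\xi_j$. Hence

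$$|c(\xi_j)-y(t_j)|\le r,\qquad|c(\xi_j)-y(t_{j+1})|\le r. \tag{9}$$

For $t\in[t_j,t_{j+1}]$, the second inequality in (8) gives
$$|y(t)-y(t_j)|\le|y(t_{j+1})-y(t_j)|\le2r .$$
So the nondecreasing function $j(t)=\max\{j\le n:t_j\le t\}$ satisfies

$$|c(\xi_{j(t)})-y(t)|\le3r\qquad\text{for all }t\in I. \tag{10}$$

**Step 2: the reversed geodesic has no left turns.** For $i<j<l$, the first inequality in (8) gives
$$\big(y(t_j)-y(t_l)\big)\times\big(y(t_i)-y(t_j)\big)\le0 .$$
By (9), the triple $(c(\xi_l),c(\xi_j),c(\xi_i))$ is not $r$-positive. Thus, for every particle and every window,

$$Q(\xi_0,\xi_n)=N(\xi_0,\xi_n)\ge0. \tag{11}$$

**Step 3: good blocks give left turns.** By Lemma 4, we can choose $\rho_0>0$ such that $\{\rho<\rho_0\}$ has at most $1/8$ of the area of $M$. Put $\sigma=L/\sqrt U$, with $L$ to be chosen below.

A *block* is a subinterval of a window made of three consecutive intervals $I_1,I_2,I_3$, each of length $\sigma$. It is *good for $x$* if $\rho(x(t))\ge\rho_0$ during at least half of $I_1$ and at least half of $I_3$.

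The flow preserves area. So the fraction of $I_1$ that $x(t)$ spends in $\{\rho<\rho_0\}$ has average at most $1/8$ over $x\in M$. By Markov's inequality, this fraction exceeds $1/2$ on at most a quarter of the area. The same holds for $I_3$. Hence *each block is good for a set of particles occupying at least half the area of $M$*.

For a good block, put $X=\int_{I_1}\dot y$ and $Y=\int_{I_2\cup I_3}\dot y$. By (3), both $\int_{I_1}|\dot y|$ and $\int_{I_3}|\dot y|$ are at least $\rho_0U\sigma/4$. For $t\in I_1$ and $t'\in I_3$ we have $\kappa\sigma\le\theta(t')-\theta(t)\le\pi/2$, so the sine of this angle is at least $\kappa\sigma/2$. The contribution of $I_2$ to $X\times Y$ is nonnegative by (8). Therefore
$$X\times Y\ge\Big(\frac{\rho_0U\sigma}4\Big)^2\frac{\kappa\sigma}2=\frac{\rho_0^2\kappa}{32}L^3\sqrt U,\qquad |X|+|Y|\le3\|\rho\|_{L^\infty}L\sqrt U .$$
Fix $L$ so large that
$$\frac{\rho_0^2\kappa}{32}L^3>24r\|\rho\|_{L^\infty}L+64r^2 .$$
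This choice does not depend on $U$. Since $U\ge1$, condition (7) holds with $4r$ in place of $r$.

So the values of $y$ at the start of $I_1$, the end of $I_1$ and the end of $I_3$ form a $4r$-positive triple. By (10), the centres of the three corresponding vertices $\xi_{j(t)}$ form an $r$-positive triple. These vertices span a left turn.

Because $j(t)$ is nondecreasing, blocks with disjoint interiors give edge-disjoint left turns. By (11), $Q(\xi_0,\xi_n)$ is at least the number of good blocks in any such family.

**Step 4: summing over windows.** A window of length $\tau$ contains $\nu=\lfloor\tau\sqrt U/(3L)\rfloor$ blocks with disjoint interiors. Increase $U_0$ so that $\nu\ge12$. Then $\nu\ge\tau\sqrt U/(6L)$.

Given $t\ge1$, divide $[0,t]$ into $k=\lfloor t/\tau\rfloor\ge t/(2\tau)$ windows of length $\tau$ and one shorter window. Fix $\nu$ such blocks in each full window. Let $G(x)$ be the number of these $k\nu$ blocks that are good for $x$.

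By Step 3, the average of $G$ over $M$ is at least $k\nu/2$. So $G\ge k\nu/2$ on a set of positive area. For $x$ in this set, Lemma 6, Step 3 and (11) give
$$Q([\tilde x(0)],[\tilde x(t)])\ge G(x)-3k\ge\frac{k\nu}4\ge\frac{\sqrt U\,t}{48L}. \qquad∎$$

## 5. Proofs of the theorems

### Proof of Theorem 1(i) and Theorem 3

Set $\lambda=(\log2)/(144L)$. We prove slightly more: for every smooth nonseparating simple closed curve $\gamma$ in $T$, there is $c_\gamma>0$ such that

$$\operatorname{length}\Phi_t(\gamma\cap M)\ge c_\gamma\,e^{\lambda\sqrt U\,t}\qquad\text{for all }t\ge1. \tag{12}$$

After modifying $\gamma$ inside a cap, we may assume that $p\notin\gamma$. Each $\Phi_t$ preserves each boundary circle. Extend it radially over the caps. This gives an isotopy of homeomorphisms of $T$ fixing $p$.

At least one of the two families in (5) has nonzero algebraic intersection number with $\gamma$. Call this family $\beta_s$. Every $\beta_s$ then meets $\Phi_t(\gamma)$.

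Fix $t\ge1$. Since $\gamma$ has zero area, we can choose $x\in M\setminus\gamma$ satisfying the conclusion of Proposition 10. For all but at most one $s$, we have $\Phi_t(x)\notin\beta_s$. For these $s$, Proposition 9 gives
$$\#(\Phi_t(\gamma)\cap\beta_s)\ge2^{-(C_\gamma+15)/3}\,e^{\lambda\sqrt U\,t}.$$
All these intersection points lie in $\Phi_t(\gamma\cap M)$, because $\beta_s\subset M$.

The parameter $s$ is a Lipschitz function on the band $\bigcup_s\beta_s$. Eilenberg's coarea inequality therefore gives
$$\int_{1/3}^{2/3}\#\big(\Phi_t(\gamma\cap M)\cap\beta_s\big)\,ds\le C\operatorname{length}\Phi_t(\gamma\cap M),$$
with $C$ depending only on $M$. This proves (12), and hence Theorem 1(i).

Only (E1)–(E3) were used, so (12) also holds for Yudovich solutions. Taking $\gamma$ to be a boundary circle of $E$ proves Theorem 3. ∎

### Proof of Theorem 1(ii)

Let $\mathcal G$ be the set of $f\in C^\infty(M)$ having an extension $F\in C^\infty(T)$ such that some regular level set of $F$ has a nonseparating component.

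*Density.* Morse functions with distinct critical values are dense in $C^\infty(T)$. Let $F$ be one. Cut $T$ along one regular level between each pair of consecutive critical values. The pieces are discs, annuli and pairs of pants. If every cutting circle separated $T$, these planar pieces would be glued along a tree, and $T$ would be a sphere. So some cutting circle is nonseparating, and $F|_M\in\mathcal G$.

*Openness.* Let $f\in\mathcal G$, with extension $F$, and let $\gamma$ be a nonseparating component of a regular level $\{F=\ell_0\}$. For small $\delta>0$, the curve $\gamma$ has an annular neighbourhood on whose two boundary circles $F$ equals $\ell_0-2\delta$ and $\ell_0+2\delta$.

If $\|f'-f\|_{C^0}<\delta$, then $f'$ has a smooth extension $F'$ with $\|F'-F\|_{C^0}<\delta$. Let $\ell\in(\ell_0-\delta,\ell_0+\delta)$ be a regular value of $F'$. The level $\{F'=\ell\}$ separates the two boundary circles of the annulus, so it contains a core circle. Thus $f'\in\mathcal G$.

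*Growth.* Let $\omega_0\in\mathcal G$. Apply the last paragraph with $f'=f=\omega_0$ and $F'=F$. By Sard's theorem, for almost every $\ell$ in an interval there is a smooth nonseparating curve $\gamma_\ell\subset\{F=\ell\}$.

For some integer $j$, the set of those $\ell$ with $c_{\gamma_\ell}\ge1/j$ has outer measure $\mu>0$. The level set $\{\omega(t)=\ell\}$ contains $\Phi_t(\gamma_\ell\cap M)$. The coarea formula and (12) give
$$\|\nabla\omega(t)\|_{L^1}=\int_{\mathbb R}\operatorname{length}\{\omega(t)=\ell\}\,d\ell\ge\frac\mu j\,e^{\lambda\sqrt U\,t}\qquad\text{for all }t\ge1. \qquad∎$$

### Proof of Theorem 2

Let $\iota$ be the reflection. Pull back the class $[h^\flat]$ by the folding map $\Sigma\to M$. The harmonic representative of the resulting class is $\iota$-invariant, so its dual field is tangent to $\partial M$. The restriction of this field to $M$ lies in $\mathcal H$ and has the same class as $h$. It therefore equals $h$, and we have the required extension.

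The mean-zero function $\psi=\Delta^{-1}\omega_0$ is odd, so it vanishes on $\partial M$. Since $\iota$ reverses orientation, $J\nabla\psi$ is $\iota$-invariant. Hence so is $u_0$. By uniqueness, the solution on $\Sigma$ stays $\iota$-invariant. It is therefore tangent to $\partial M$, and it restricts to a smooth solution of (1) on $M$.

The vorticity and boundary circulations of this restriction do not depend on $A$ at time zero. Its vorticity is nonnegative, and it is nonzero because $0\notin\mathcal G$. By orthogonality,
$$\|u_0\|_{L^2(M)}\ge A\|h\|_{L^2(M)} .$$
So (2) holds with fixed $a$ and $B$ for all large $A$. Theorem 1(ii) gives the stated bound, after renaming $\lambda$.

For $g\ge2$, let $M$ be a hyperbolic surface of genus one with $g-1$ geodesic boundary circles. Its double $\Sigma$ is a closed hyperbolic surface of genus $g$. Take a nonzero bump function $f\geq0$ supported in a nonseparating annulus in the interior of $M$, depending only on the transverse coordinate. Then $f\in\mathcal G$, and its odd extension $\omega_0$ satisfies the hypotheses above.

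Finally, approximate $\omega_0$ uniformly by a finite sum $\omega_0'$ of odd Laplace eigenfunctions. Put $u_0'=J\nabla\Delta^{-1}\omega_0'+Ah$, with $A$ large and fixed. This field is real-analytic. The inequalities in (2) are strict and $\mathcal G$ is $C^0$-open. So Theorem 1(ii) applies to $u_0'|_M$ when the approximation is close enough. ∎

**Remark.** The exponential order in Theorem 1(i) is optimal. If $\omega_0\equiv1$, then $v$ is independent of time. So $u$ is bounded in $C^1$, and the length of every smooth curve grows at most exponentially.
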